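\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Infinite s-embeddings]{Infinite s-embeddings of planar Ising models: existence and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An s-embedding, in the sense of Chelkak, draws a planar Ising model as a tiling by tangential quadrilaterals whose shapes encode the coupling constants. Such tilings were known to exist for finite graphs and for special infinite families. We prove that an Ising model on an infinite planar graph has a proper s-embedding if and only if its quad-graph has no multiple edge. The degrees and the ferromagnetic couplings are arbitrary. The main tool is a Ring Lemma with an explicit constant. A large-scale version of it shows that, for a critical isoradial model with bounded angles, every s-embedding that fills the plane is a Lorentz image of the rhombic tiling. We also give an example showing that the corresponding existence statement for t-embeddings of infinite dimer models is false.

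\medskip\noindent\textbf{Mathematics Subject Classification (2020):} 52C26, 52C20, 82B20, 05C10.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorems of Koebe and Tutte draw a planar graph in a way adapted to its random walk. For the Ising model, the appropriate drawing was found by Chelkak \cite{Ch1,Ch2}. His s-embeddings carry a discrete complex analysis which, under geometric assumptions, yields conformal invariance and crossing estimates far beyond regular lattices \cite{Ch2,Mah}.

A ferromagnetic Ising model on a planar graph is encoded by a \textbf{weighted quadrangulation} $(\Lambda,\theta)$. Here $\Lambda$ is a locally finite bipartite cell decomposition of a connected surface $\Sigma\subset\mathbb S^2$, and all its faces have four sides. The $\circ$-vertices carry the spins, and the $\bullet$-vertices are the faces of the original graph. A face $z$ of $\Lambda$ corresponds to an edge with coupling constant $J_z>0$, and its weight $\theta_z\in(0,\pi/2)$ is given by $\tan(\theta_z/2)=e^{-2J_z}$. We call $\Lambda$ \textbf{simple} if it has no multiple edge.

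A quadrilateral, convex or not, is \textbf{tangential} if it is cut into four triangles by segments that join an interior point, its center, to the vertices and bisect the angles.

\begin{defn}
An \textbf{s-embedding} of $(\Lambda,\theta)$ is an orientation-preserving homeomorphism $S$ from $\Sigma$ onto a subset of $\C$ that maps every face $z$ to a tangential quadrilateral satisfying
\begin{equation}\label{weight}
\frac{\sin\varphi_0^\bullet\,\sin\varphi_1^\bullet}{\sin\varphi_0^\circ\,\sin\varphi_1^\circ}=\tan^2\theta_z ,
\end{equation}
where $\varphi_i^\bullet$ and $\varphi_i^\circ$ are the half-angles at its vertices. It \textbf{fills the plane} if $S(\Sigma)=\C$.
\end{defn}

In the terminology of \cite{Ch2}, these are the proper non-degenerate s-embeddings. The finite case is understood. The following statement is essentially due to Kenyon--Lam--Ramassamy--Russkikh \cite{KLRR}; see also Galashin \cite{Ga1,Ga2}.

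\begin{thm}[Finite s-embeddings]\label{finite}
Let $\Lambda$ be a finite simple quadrangulation of a closed disk bounded by four edges. For any weights, $(\Lambda,\theta)$ has an s-embedding. The image of one face can be prescribed to be any positively oriented tangential quadrilateral satisfying \eqref{weight}.
\end{thm}

Criticality, however, is a property of infinite graphs. A basic question of the theory is therefore \textbf{whether an arbitrary infinite planar Ising model has an s-embedding}; see the discussions in \cite{Ch1,Ch2,Mah}. Our first result answers it.

\begin{thm}[Existence of s-embeddings]\label{existence}
An infinite weighted quadrangulation $(\Lambda,\theta)$ of a domain $\Sigma\subset\mathbb S^2$ has an s-embedding if and only if $\Lambda$ is simple.
\end{thm}

\begin{rem}
Nothing is assumed about the degrees, the weights or the number of ends. The image is an open set in which the tiling is locally finite. As for circle packings, it cannot always be the whole plane, even if $\Sigma$ is simply connected (Example \ref{darts}).
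\end{rem}

The difficulty is that tiles may collapse or blow up along an exhaustion. We exclude this by the following estimate, whose full form is Lemma \ref{ring}.

\begin{thm}[Uniform Ring Lemma]\label{ringintro}
Let $S$ be an s-embedding that either fills the plane or is as in Theorem \ref{finite}. Let $vv'$ be an edge between interior vertices, and suppose that $\sin\theta_z,\cos\theta_z\ge\sigma$ for all faces $z$ at $v$ or $v'$. Then the perimeters of the two tiles along $vv'$ have ratio at most $(5/\sigma)^{2(\deg v+\deg v')}$.
\end{thm}

We turn to uniqueness. For an s-embedding $S_0$ of a simply connected surface, the origami function $Q_0$ is defined by $Q_0(v^\bullet)-Q_0(v^\circ)=|S_0(v^\bullet)-S_0(v^\circ)|$ along the edges. We call $S$ a \textbf{Lorentz image} of $S_0$ if, on the vertices,
\begin{equation}\label{lorentz}
S=a^2S_0+b^2\overline{S_0}+2ab\,Q_0+\mathrm{const},\qquad a,b\in\C,\quad |a|>|b|.
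\end{equation}
This is the action of the similarities of $\R^{2,1}$ on the surface $(S_0,Q_0)$. A tiling by rhombi is an s-embedding in which $\theta_z$ is the half-angle at the $\bullet$-vertices. These are the critical isoradial weights, and they include the critical square, triangular and hexagonal lattices.

\begin{thm}[Rigidity of s-embeddings]\label{rigidity}
Let $S_0$ be a tiling of the plane by unit rhombi whose angles are bounded away from $0$, and let $(\Lambda,\theta)$ be its weighted quadrangulation.
\begin{enumerate}
\item Every s-embedding of $(\Lambda,\theta)$ that fills the plane is a Lorentz image of $S_0$.
\item Let $S_k$ be s-embeddings as in Theorem \ref{finite}, of weighted quadrangulations that contain any given finite part of $(\Lambda,\theta)$ when $k$ is large. If $S_k=S_0$ on a fixed face, then $S_k\to S_0$ at every vertex.
\end{enumerate}
\end{thm}

No assumption is made on the shapes or sizes of the competing tiles. The theorem is an Ising counterpart of the rigidity of the hexagonal packing \cite{RS}. It is also a discrete form of Calabi's theorem that entire maximal graphs in $\R^{2,1}$ are planes \cite{Ca}.

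An s-embedding is a special t-embedding of a bipartite dimer model, and the vertices of a t-embedding are the centers of a circle pattern \cite{KLRR,CLR}. For dimers, the role of simplicity is played by the strict Hall condition:
\begin{enumerate}[(H)]
\item Every finite nonempty set $R$ of vertices of one color has at least $|R|+2$ neighbors.
\end{enumerate}
Theorem \ref{existence} does not extend to this setting.

\begin{thm}[Non-existence of t-embeddings]\label{dimer}
There is a bipartite cell decomposition of the plane, with vertex degrees at most $4$, face degrees at most $6$ and edge weights in $\{1,2,3\}$, that satisfies (H) and has no t-embedding.
\end{thm}

The infinite s-embeddings known previously come from additional structure, such as isoradial graphs \cite{CS2}, the circle patterns of Lis \cite{Lis} and critical doubly periodic models \cite{Ch2,KLRR}. General existence theorems for t-embeddings of graphs with boundary were obtained by Galashin \cite{Ga1,Ga2} through total positivity, and by Basok--Laslier--Russkikh \cite{BLR} through stationary measures on T-graphs. We know of no earlier existence result for general infinite Ising models.

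Our method comes from the work of Ge--Yu--Zhou \cite{GYZ} on infinite ideal circle patterns, which builds on Rodin--Sullivan \cite{RS} and He \cite{He}. If neighboring circles had incomparable sizes, a cluster of circles would collapse. Ge--Yu--Zhou show that an embedded pattern has no room for the large circles bordering such a cluster, and the resulting Ring Lemma lets them pass to the limit in an exhaustion. We follow this scheme. Since no angle is prescribed here, their angle count is unavailable. We replace it by an argument on the level sets of Smirnov's function $H$, in the spirit of the $K_{3,3}$ argument for Tutte's theorem \cite{Tu}. The sign count in the Appendix is of the kind used in \cite{GGT}.

Section \ref{sec:pre} recalls the description of s-embeddings by spinors. Section \ref{sec:ring} proves the Ring Lemma. In Section \ref{sec:exist} we deduce Theorem \ref{existence} and give the two examples, and in Section \ref{sec:rigid} we prove Theorem \ref{rigidity}. The Appendix contains a proof of Theorem \ref{finite} in the form stated above.

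\section{Preliminary}\label{sec:pre}

The formalism of this section is that of \cite{Ch2}. We include the short proofs.

\subsection{Tangential quadrilaterals and spinors}

Fix a face $z$ with vertices $v_j$, $j\in\mathbb Z/4$, in counterclockwise order, and sides $c_j=v_{j-1}v_j$. Put $(s_j,\theta_j)=(1,\theta_z)$ if $v_j$ is a $\bullet$-vertex, and $(s_j,\theta_j)=(-1,\frac\pi2-\theta_z)$ otherwise. Let $a_j=\cos\theta_j$. Define unit vectors $e_j\in\C$, $j\in\mathbb Z$, by $e_0=1$ and $e_{j+1}=e^{-i\theta_j}e_j$. Then
\begin{equation}\label{prop}
e_{j+2}=-ie_j,\qquad e_j=a_{j-1}e_{j-1}+a_je_{j+1}.
\end{equation}

\begin{lem}\label{local}
Let $A\in GL_2^+(\R)$ act on $\C$, and put $\X_j=Ae_j$. The formula
\begin{equation}\label{center}
S(v_j)-S(z)=s_ja_j\X_j\X_{j+1}
\end{equation}
defines a positively oriented tangential quadrilateral with center $S(z)$ that satisfies \eqref{weight}. Its half-angle at $v_j$ is the angle between $\X_j$ and $\X_{j+1}$, and $S(v^\bullet)-S(v^\circ)=\X_j^2$ along $c_j$. Every such quadrilateral arises from a matrix $A$, which is unique up to sign.
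\end{lem}

\begin{proof}
We have $\X_{j+1}/\X_j\in\R_+e^{-i\varphi_j}$, where the four numbers $\varphi_j$ are positive and sum to $\pi$. By \eqref{prop}, $S(v_j)-S(v_{j-1})=s_j\X_j^2$. Hence the triangle $S(z)S(v_{j-1})S(v_j)$ is positively oriented, with angles $\pi-\varphi_{j-1}-\varphi_j$, $\varphi_{j-1}$ and $\varphi_j$. The angles at $S(z)$ sum to $2\pi$, so the four triangles form a tangential quadrilateral. The left side of \eqref{weight} is a cross-ratio of the lines $\R\X_j$. It is therefore independent of $A$, and it equals $\tan^2\theta_z$ for $A=I$.

Conversely, given the quadrilateral, choose square roots $\X_j$ of the vectors $S(v^\bullet)-S(v^\circ)$ with $\X_{j+1}/\X_j\in\R_+e^{-i\varphi_j}$. The cross-ratios agree, so there is $A\in GL_2^+(\R)$ with $Ae_j\in\R_+\X_j$. A tangential quadrilateral is determined up to homothety by the directions of its sides, so a positive multiple of $A$ gives the required one.
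\end{proof}

For an s-embedding we write $A_z$ for this matrix. We regard $S$ as affine on each of the four triangles of every face.

\begin{lem}\label{transition}
Let $S$ and $S_0$ be s-embeddings of the same weighted quadrangulation of a simply connected surface, with matrices $A_z$ and $A_z^0$. The signs of $B_z=\pm A_z(A_z^0)^{-1}$ can be chosen so that $B_z\xi=B_{z'}\xi$ whenever $z,z'$ share an edge $v^\bullet v^\circ$ and $\xi^2=S_0(v^\bullet)-S_0(v^\circ)$. If $B_z$ is independent of $z$, then $S$ is a Lorentz image of $S_0$.
\end{lem}

\begin{proof}
Both $B_z\xi$ and $B_{z'}\xi$ are square roots of $S(v^\bullet)-S(v^\circ)$, so they agree up to a sign. The half-angles at an interior vertex sum to $\pi$. Thus, in each embedding, a square root carried from face to face around the vertex returns with the opposite sign. The product of our signs around the vertex is therefore $+1$, and simple connectivity gives the first claim. If $B_z\xi=a\xi+b\bar\xi$ for all $z$, squaring gives \eqref{lorentz}.\end{proof}

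\subsection{The function $H$ and monotone paths}

A \textbf{local spinor} on $z$ is a sequence $X_j=\ell(e_j)$, where $\ell$ is a real linear form. Put $|X|_z=\|\ell\|$. By \eqref{prop},
\begin{equation}\label{real}
|X|_z^2=X_j^2+X_{j+2}^2,\qquad X_j=a_{j-1}X_{j-1}+a_jX_{j+1}.
\end{equation}
The angle of $z$ at $v_j$ is \textbf{marked} if $X_jX_{j+1}<0$. If no $X_j$ vanishes, exactly one angle of $z$ is marked.

Let $S$ be an s-embedding of a simply connected surface, and let $\alpha\in\R$. On every face, $X_j=\Re(e^{-i\alpha}\X_j)$ is a local spinor, defined up to sign. Define $H=H^\alpha$, up to an additive constant, by
\begin{equation}\label{H}
H(v^\bullet)-H(v^\circ)=X_j^2\ \text{ along }c_j,\qquad H(v_j)-H(z)=s_ja_jX_jX_{j+1},
\end{equation}
and extend it affinely to the triangles. These formulas are consistent by \eqref{real}. The oscillation of $H$ on the face $z$ is at most $2|X|_z^2$. With $Q=H^0+H^{\pi/2}$ we have
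\begin{equation}\label{null}
2H^\alpha=\Re(e^{-2i\alpha}S)+Q+\mathrm{const}.
\end{equation}
On the triangle over $c_j$ one has $dQ=\Re(\overline{\X_j}\X_j^{-1}dS)$. Thus $|\nabla Q|=1$ in the coordinate $S$.

We call $\alpha$ \textbf{generic} if $X$ vanishes on no edge. This excludes countably many values. For generic $\alpha$, every interior vertex has exactly one marked angle, because its half-angles sum to $\pi$.

\begin{lem}\label{monotone}
Let $\alpha$ be generic, and suppose $\sin\theta_z,\cos\theta_z\ge\sigma$.
\begin{enumerate}
\item Every point of $z$ is joined within $z$ to a $\bullet$-vertex by a path along which $H$ does not decrease.
\item If the marked angle of $z$ is at a $\bullet$-vertex, then $H$ increases along the path from this vertex through the center to the opposite vertex. It gains at least $\sigma^3|X|_z^2$.
\end{enumerate}
The same statements hold for $-H$ and the $\circ$-vertices.
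\end{lem}

\begin{proof}
(1) First move to the highest corner of a triangle containing the point. From a $\circ$-vertex, continue along a side. From the center, continue to a $\bullet$-vertex whose angle is not marked.

(2) Say the mark is at $v_0$ and $X_1,\dots,X_4>0$. By \eqref{H}, the two gains are $a_0X_1X_4$ and $a_2X_2X_3$. By \eqref{real}, $X_2\ge\sigma(X_1+X_3)\ge\sigma|X|_z$, and likewise $X_3\ge\sigma|X|_z$.
\end{proof}

\section{Collapsing clusters and the Ring Lemma}\label{sec:ring}

\subsection{Crosses}

All paths below are polygonal.

\begin{defn}
A \textbf{cross} for a continuous function $H$ on a surface is a pair of paths $\gamma_+,\gamma_-$ such that:
\begin{enumerate}
\item $H>\max_{\gamma_-}H$ at both ends of $\gamma_+$;
\item $H<\min_{\gamma_+}H$ at both ends of $\gamma_-$;
\item the intersection number of $\gamma_+$ and $\gamma_-$ is odd.
\end{enumerate}
An s-embedding is \textbf{cross-free} if no $H^\alpha$ has a cross.
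\end{defn}

The intersection number is defined because neither path contains an end of the other. Since the inequalities are strict, \emph{the absence of crosses is preserved under locally uniform limits}.

Since the two paths meet, the sets $P=\{H>\max_{\gamma_-}H\}$ and $N=\{H<\min_{\gamma_+}H\}$ are disjoint. Prolonging $\gamma_+$ within $P$ and $\gamma_-$ within $N$ therefore creates no new intersection.

\begin{lem}\label{crossfree}
An s-embedding that fills the plane, or that is as in Theorem \ref{finite}, is cross-free.
\end{lem}

\begin{proof}
Two closed curves on the sphere have even intersection number. It thus suffices to close up $\gamma_+$ and $\gamma_-$ without creating intersections.

Suppose $S$ fills the plane, and rotate so that $\alpha=0$. By \eqref{null},
\[
2H(w')-2H(w)\ge\Re(w'-w)-|w'-w|\qquad(w,w'\in\C).
\]
The right side vanishes on the horizontal ray to the right of $w$. It tends to $0$ as $\Re w'\to+\infty$ in any horizontal strip. Hence two points of $P$ are joined within $P$ by two horizontal segments and a distant vertical one. Moving to the left, we see in the same way that $N$ is connected.

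In the finite case we may assume that $\alpha$ is generic. By Euler's formula, the number of faces exceeds the number of interior vertices by one. So exactly three boundary vertices have no marked angle; call them roots. By Lemma \ref{monotone}, the ends of $\gamma_+$ can be prolonged within $P$ to $\bullet$-roots, and the ends of $\gamma_-$ within $N$ to $\circ$-roots. One color has a single root. If necessary, join the two roots of the other color by an arc outside the disk.
\end{proof}

\begin{lem}[Three forks]\label{forks}
Let $T$ be a polygonal tree in a planar surface, with a vertex $o$ of degree three, and let $M>0$. Suppose that each component of $T\setminus\{o\}$ contains exactly two leaves, one with $H=M$ and one with $H=-M$. Suppose also that $|H|<M$ on the rest of $T$. Then $H$ has a cross.
\end{lem}

\begin{proof}
As we go around $T$, the two leaves of each branch are consecutive. Replacing $H$ by $-H$ if necessary, we meet the positive leaf of the first branch just before its negative leaf. Take these two leaves, the positive leaf of the second branch and the negative leaf of the third. Their signs alternate around $T$. The path in $T$ between the positive two and the path between the negative two form a cross.
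\end{proof}

\subsection{The Ring Lemma for s-embeddings}

\begin{lem}[Ring Lemma]\label{ring}
Let $S$ be cross-free. Let $z,z'$ be the faces along an edge $c=vv'$ between interior vertices. Suppose that $\sin\theta,\cos\theta\ge\sigma$ on all faces at $v$ or $v'$. Then, for every $\alpha$,
\[
|X|_{z'}\le(5/\sigma)^{\deg v+\deg v'}|X|_z .
\]
\end{lem}

\begin{proof}
Put $L=5/\sigma$ and $m=\deg v+\deg v'$, and suppose $|X|_{z'}>L^m|X|_z$. Fewer than $m$ faces contain $v$ or $v'$. Hence one of the numbers $\eta=L^{-i}|X|_{z'}$, $1\le i\le m$, has the following property. Each such face $y$ is either \emph{small}, with $|X|_y\le\eta$, or \emph{large}, with $|X|_y\ge L\eta$. The face $z$ is small and $z'$ is large.

\emph{The cluster.} Start at $z$ and turn around $v$, away from $c$, until a large face is entered, through an edge $c'$. Do the same around $v'$ to get $c''$. Let $Z$ be the union of the small faces visited. The edges $c,c',c''$ are distinct because $\Lambda$ is simple. Normalize $H=0$ at the midpoint of $c$. Every face of $Z$ contains $v$ or $v'$, so $|H|\le3\eta^2$ on $Z$.

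\emph{Its large neighbors.} Let $y$ be the large face along one of $c,c',c''$, and label that side $c_1=v_0v_1$. Then $|X_1|\le\eta$, and \eqref{real} gives
\[
|X_3|\ge(L-1)\eta,\qquad |X_0|,|X_2|\ge\bigl(\sigma(L-1)-1\bigr)\eta\ge3\eta .
\]
So $y$ has only one side in common with a small face. In particular, the three large faces are distinct.

Follow the boundary of $y$ from the midpoint of $c_1$. If we pass through the $\circ$-end of $c_1$, then $H$ increases linearly along the next side and reaches at least $6\eta^2$. If we pass through the $\bullet$-end, then $H$ decreases linearly and reaches at most $-6\eta^2$. Push these two paths slightly into the interior of $y$, keeping their starting point, and stop them when $|H|$ first equals $4\eta^2$. One ends at the level $4\eta^2$ and the other at $-4\eta^2$.

Finally, join the midpoints of $c,c',c''$ by a tripod in the interior of $Z$. The resulting tree satisfies Lemma \ref{forks} with $M=4\eta^2$, a contradiction.
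\end{proof}

\begin{proof}[Proof of Theorem \ref{ringintro}]
By Lemma \ref{local} and \eqref{real}, half the perimeter of a tile is the sum of $|X|_z^2$ over $\alpha=0$ and $\alpha=\pi/2$. Apply Lemmas \ref{crossfree} and \ref{ring}.
\end{proof}

\section{The existence of infinite s-embeddings}\label{sec:exist}

\subsection{Proof of the existence theorem}

\begin{proof}[Proof of Theorem \ref{existence}]
Two edges with the same ends would be mapped to the same segment, so simplicity is necessary. Assume now that $\Lambda$ is simple.

\emph{Step I: finite approximations.} Fix a face $z_0$. Let $P_1\subset P_2\subset\cdots$ be finite sets of faces that contain $z_0$, are connected through edges, and exhaust $\Lambda$. The boundaries of the faces of $P_k$ form a $2$-connected simple bipartite graph on the sphere. Each of its faces is therefore bounded by a cycle of even length at least four.

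In each such face not belonging to $P_k$, draw a parallel copy of the boundary cycle and join corresponding vertices. Then join a new central vertex to every second vertex of the copy. This gives a simple quadrangulation of the sphere. Give the new faces the weight $\pi/4$, and remove one of them. By Theorem \ref{finite}, the resulting disk has an s-embedding $S_k$ with $A_{z_0}=I$ and $S_k(z_0)=0$. It is cross-free by Lemma \ref{crossfree}.

\emph{Step II: no tile degenerates.} Let $z$ be a face of $\Lambda$, and join it to $z_0$ by a chain of adjacent faces. For large $k$, all faces touching this chain belong to $P_k$. Applying Lemma \ref{ring} along the chain in both directions, we find $C_z$, independent of $k$ and $\alpha$, with
\[
C_z^{-1}\le|X|_z\le C_z .
\]
Now $|X|_z=|A_z^{T}e^{i\alpha}|$. So both singular values of $A_z$ lie in $[C_z^{-1},C_z]$, and $A_z$ stays in a compact subset of $GL_2^+(\R)$.

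By a diagonal argument, a subsequence of $S_k$ converges locally uniformly to a map $S:\Sigma\to\C$. By Lemma \ref{local}, $S$ maps each face onto a positively oriented tangential quadrilateral satisfying \eqref{weight}. The angles at each vertex still sum to $2\pi$. Thus $S$ is a local homeomorphism.

\emph{Step III: injectivity.} Suppose $S(x)=S(x')$ with $x\ne x'$. Choose disjoint closed disks around $x$ and $x'$, on each of which $S$ is injective. Winding numbers are stable under uniform convergence. Hence, for large $k$, the map $S_k$ takes the value $S(x)$ in both disks. This contradicts the injectivity of $S_k$.
\end{proof}

\begin{ex}\label{darts}
Let $D(s,t)$ be the rhombus with $\bullet$-vertices $\pm s$ and $\circ$-vertices $\pm it$. Take positive numbers $t_n$ increasing strictly to $1$. In the sequence
\[
D(t_1,t_1)\subset D(t_2,t_1)\subset D(t_2,t_2)\subset D(t_3,t_2)\subset\cdots
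\]
each step adds two symmetric darts, which are tangential. We obtain a tiling $S_0$ of an open square, and we define its weights by \eqref{weight}.

Let $S$ be any s-embedding with these weights. Each new dart shares two sides with earlier tiles, and the corresponding vectors $\xi$ of Lemma \ref{transition} are linearly independent over $\R$. By induction, $B_z$ is constant. So $S$ is a Lorentz image of $S_0$. Since $Q_0$ is $1$-Lipschitz, $S$ has bounded image.
\end{ex}

\subsection{s-embeddings vs. t-embeddings}

Let $G$ be a bipartite cell decomposition of the plane with positive edge weights. A \textbf{t-embedding} is an embedding of its dual with convex faces such that:
\begin{itemize}
\item the edge lengths are gauge equivalent to the weights;
\item the angles of the black faces sum to $\pi$ at every vertex.
\end{itemize}
Let $K$ be a real Kasteleyn matrix of $G$. Its entries are the weights, with signs whose product around a face of degree $2l$ is $(-1)^{l+1}$. We use the following fact from \cite{KLRR,CLR}. The edge vectors of a t-embedding, oriented consistently around the black faces, have the form $q(\beta)K(\beta,w)p(w)$. Here $q$ and $p$ are nowhere vanishing complex functions on the black and white vertices. Since the black faces close up, $Kp=0$.

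\begin{proof}[Proof of Theorem \ref{dimer}]
\emph{The graph.} We build $G$ outwards, keeping a cyclic list of active white vertices. Each move places a new black vertex on the outside. It joins this vertex to $k\in\{2,3\}$ consecutive active vertices, with $K=1$, and to one new white vertex, with $K=-k$.

Start with the list $(a,b,d)$. A move on $(b,d)$ creates $c$, and a move on $(d,a)$ creates $e$. The list is now $(a,b,c,d,e)$. Then repeat the following round of five moves forever. In each move, the new vertex replaces the underlined one and takes over its name:
\[
(c,\underline d,e),\qquad(b,\underline c,d),\qquad(d,\underline e,a),\qquad(\underline a,b),\qquad(a,\underline b).
\]

The result is a cell decomposition of the plane into quadrilaterals and hexagons, with vertex degrees $3$ and $4$. All signs around the central hexagon are positive. In any other face, the two signs agree at the black vertex that closes the face, and they differ at its other black vertices. So $K$ is a Kasteleyn matrix for the weights $|K|$.

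\emph{Condition (H).} The vertices of a finite black set $R$ create $|R|$ distinct white vertices, and the earliest vertex of $R$ has two older neighbors. The vertices of a finite white set $R$ are replaced by $|R|$ distinct moves. The vertex of $R$ replaced first already has two neighbors before that move. This proves (H).

\emph{Nested pentagons.} Let $V(a),V(b),V(d)$ be the standard basis of $\R^3$ for the three initial vertices. For a new white vertex, let $V$ be the mean of the values at the $k$ vertices used in its move. All these points lie in the plane $x_1+x_2+x_3=1$.

After $n\ge1$ rounds the active points form a convex pentagon $U_n$. Indeed, each move pushes a vertex along a side, or into the triangle that it forms with its neighbors. The coordinate $x_3$ is nonnegative, and it vanishes at $a$ and $b$. A round transforms its other three values by
\[
d'=(c+d+e)/3,\qquad c'=(c+d')/3,\qquad e'=(e+d')/3 .
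\]
Two rounds multiply their maximum by at most $7/9$. Hence no point lies in the interior of every $U_n$.

\emph{The contradiction.} Suppose that a t-embedding exists. The equation $Kp=0$ says that $p$ obeys the same averaging rule as $V$. So $p=\Pi\circ V$ for a linear map $\Pi:\R^3\to\C$. There is thus $\zeta\in\R^3$ with
\[
\Im\bigl(\overline{p(w)}\,p(w')\bigr)=\det\bigl(\zeta,V(w),V(w')\bigr)\quad\text{for all white }w,w'.
\]
Let $w,w'$ be consecutive active vertices at the start of a round. During this round they become consecutive neighbors of a black vertex, with $K=1$ on both edges. The corresponding black face is convex. Its angles are less than $\pi$, because at least two black angles meet at each vertex of the embedding.

Hence these determinants are nonzero, and they have the same sign for all such pairs in cyclic order. The line $\R\zeta$ therefore passes through the interior of every $U_n$, which is impossible.
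\end{proof}

\section{The rigidity of s-embeddings}\label{sec:rigid}

In this section $S_0$ is the rhombic tiling of Theorem \ref{rigidity}, and $S$ is a cross-free s-embedding of the same $(\Lambda,\theta)$. We use $S_0$ to identify $\Sigma$ with $\C$. Fix a generic $\alpha$, and let $X$ and $H$ be associated with $S$. The constants $C,K_0,K,\varepsilon$ depend only on the angle bound.

\subsection{Discrete analysis on rhombic tilings}

With $B_z$ as in Lemma \ref{transition}, define $F(z)\in\C\setminus\{0\}$ by
\[
\Re(e^{-i\alpha}B_z\xi)=\Re(F(z)\xi)\qquad(\xi\in\C).
\]
Then $|F(z)|=|X|_z$. For adjacent rhombi, the number $\Re\bigl(F\cdot(v^\bullet-v^\circ)^{1/2}\bigr)$ is the same on both sides of their common edge. Up to a constant phase, this says that $F$ is s-holomorphic in the sense of Chelkak--Smirnov \cite{CS2}, and $H$ is a positive multiple of their function $H$.

The increments $F(z)(v^\bullet-v^\circ)+\overline{F(z)}$ along the edges are well defined and have a primitive $I$. Along the $\bullet$-diagonal $vv'$ of a rhombus $z$,
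\begin{equation}\label{primitive}
I(v')-I(v)=F(z)(v'-v),\qquad H(v')-H(v)=\tfrac12\Re\bigl(F(z)^2(v'-v)\bigr).
\end{equation}

Let $G^\bullet$ and $G^\circ$ be the graphs of diagonals, with their isoradial random walks. We use three known facts.
\begin{enumerate}[(A)]
\item \cite[Lemma 3.8]{CS2} The function $H$ is subharmonic on $G^\bullet$ and superharmonic on $G^\circ$.
\item \cite[Theorem 3.12]{CS2} If $|H|\le M$ on $B(z,r)$ and $r\ge C$, then $|F(z)|\le CM^{1/2}r^{-1/2}$. Moreover, $|F(z)-F(z')|\le CM^{1/2}r^{-3/2}$ for $z'$ adjacent to $z$.
\item (Weak Beurling estimate, \cite[Proposition 2.11]{CS1}.) There is $K_0$ with the following property. Let $\rho\ge1$, and let $\Gamma$ be a path from $B(x,\rho)$ to infinity. With probability at least $1/2$, either walk started in $B(x,\rho+2)$ visits a vertex of a rhombus meeting $\Gamma$ before leaving $B(x,K_0\rho-4)$.
\end{enumerate}
By Lemma \ref{monotone}, every point is the start of a path to infinity along which $H$ does not decrease, and of one along which $H$ does not increase.

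\subsection{A Ring Lemma at large scales}

The next lemma provides the forks that came from single large faces in Lemma \ref{ring}.

\begin{lem}\label{growth}
There is $K$ with the following property. Let $M>0$ and $r\ge1$. Suppose that $|H(x)|\le M$, and that $|H|\ge2M$ somewhere in $B(x,r)$. Then $B(x,K^2r)$ contains paths from $x$ to both levels $2M$ and $-2M$ along which $|H|<2M$ except at the final point.
\end{lem}

\begin{proof}
By symmetry, assume $H\le-2M$ somewhere in $B(x,r)$. It suffices to find the path to the level $2M$ inside $B(x,Kr)$. The same argument, applied to $-H$, $G^\circ$ and the radius $Kr$, then gives the other path.

Put $u=H+2M$, so that $u(x)\ge M$. There is a path $\Gamma$ from $B(x,r)$ to infinity on which $u\le0$. For $\rho\ge r$, let $\Omega_\rho$ be the component of $\{u>0\}\cap B(x,\rho)$ containing $x$, and let $m(\rho)=\sup_{\Omega_\rho}u$. We claim that
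\begin{equation}\label{decay}
m(\rho)\le(1-\varepsilon/2)\,m(K_0\rho).
\end{equation}

Write $\Omega=\Omega_{K_0\rho}$ and $m=m(K_0\rho)$. Call a $\bullet$-vertex $v$ \emph{high} if $v\in\Omega\cap B(x,K_0\rho-4)$ and $u(v)>(1-\varepsilon)m$. Let $z$ contain the marked angle of a high vertex $v$. The increasing path of Lemma \ref{monotone}(2) stays in $\Omega$, so $|X|_z^2\le C\varepsilon m$. The degrees are bounded, so Lemma \ref{ring} gives a bound of the same form on every rhombus at $v$. If $\varepsilon$ is small enough, then $u>0$ on all these rhombi. They therefore lie in $\Omega$ and do not meet $\Gamma$.

Start the walk at a $\bullet$-vertex $v_0\in\Omega\cap B(x,\rho+2)$, and stop it at the first vertex that is not high. It stops in $\Omega$, where $u\le m$. By (C), with probability at least $1/2$ it stops inside $B(x,K_0\rho-4)$, and then $u\le(1-\varepsilon)m$. By (A), $u(v_0)\le(1-\varepsilon/2)m$. Together with Lemma \ref{monotone}(1), this proves \eqref{decay}.

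A bounded number of iterations gives $m(Kr)>4M$. Take a path in $\Omega_{Kr}$ from $x$ to a point with $u>4M$, and stop it when $u$ first equals $4M$.
\end{proof}

Normalize $H(0)=0$, and put $M(R)=\max_{|x|\le R}|H(x)|$.

\begin{lem}\label{doubling}
$\limsup_{R\to\infty}M(2R)/M(R)<\infty$.
\end{lem}

\begin{proof}
Suppose the ratio tends to infinity along $R_k\to\infty$, and put $h_k(x)=H(R_kx)/M(R_k)$. Passing to a subsequence, we may assume that $\sup_B|h_k|$ converges in $[0,\infty]$ for every open disk $B$ with rational center and radius. Let $U$ be the union of the disks for which the limit is finite, and let $E=\C\setminus U$.

The set $U$ contains the open unit disk, and the $h_k$ are uniformly bounded on its compact subsets. There are points $y_k$ with $|y_k|\le2$ and $|h_k(y_k)|\to\infty$. The monotone paths from $y_k$ cross every circle of radius greater than $2$ about the origin. Each such circle therefore meets $E$, and $E$ is infinite.

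Choose three points of $E$, and a point $o$ of the open unit disk that is not collinear with any two of them. Let $p_1,p_2,p_3$ be the first points of $E$ on the three segments from $o$. Let $x_i\in[o,p_i]$ be at distance $\delta$ from $p_i$. For small $\delta$ the disks $B(x_i,2K^2\delta)$ are disjoint, and each of them avoids the other two segments.

The segments $[o,x_i]$ lie in $U$, so $|h_k|\le M$ on them for some $M>0$ independent of $k$. Since $p_i\in E$, for large $k$ we have $|h_k|\ge2M$ somewhere in $B(x_i,2\delta)$. Lemma \ref{growth} gives paths in $B(x_i,2K^2\delta)$ from $x_i$ to the levels $\pm2M$ of $h_k$. In the union of these two paths with $[o,x_i]$, take a minimal subtree containing $o$ and the two final points. The three subtrees together satisfy Lemma \ref{forks}. So $H$ has a cross, a contradiction.
\end{proof}

\subsection{Proof of the rigidity theorem}

\begin{proof}[Proof of Theorem \ref{rigidity}]
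We first show that every cross-free $S$ is a Lorentz image of $S_0$. Let $R_k\to\infty$, and set
\[
h_k(x)=\frac{H(R_kx)}{M(R_k)},\qquad f_k(x)=\Bigl(\frac{R_k}{M(R_k)}\Bigr)^{1/2}F(R_kx),
\]
where $F$ is taken to be constant on each rhombus. By Lemma \ref{doubling}, the $h_k$ satisfy a common polynomial bound for large $k$. By (B), a subsequence of $f_k$ converges locally uniformly to a continuous function $f$.

By \eqref{primitive}, the form $f(x)\,dx$ has a primitive, so $f$ is entire. Also $h_k\to h=\frac12\Re\int_0^xf^2$ locally uniformly. The function $h$ has polynomial growth, and $\max_{|x|\le1}|h|=1$. Hence $f^2$ is a nonzero polynomial.

At a zero of $f$, the harmonic function $h$ would have a saddle. Four short segments from that point, alternately ascending and descending, would form a cross. But $h$ is a limit of functions without crosses. So $f$ is a nonzero constant. For any two rhombi $z,z'$,
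\[
\frac{F(z)}{F(z')}=\frac{f_k(z/R_k)}{f_k(z'/R_k)}\longrightarrow1,
\]
and therefore $F$ is constant. Using two generic values of $\alpha$ that are distinct modulo $\pi$, we find that $B_z$ is constant. By Lemma \ref{transition}, $S$ is a Lorentz image of $S_0$.

Part (1) now follows from Lemma \ref{crossfree}. For part (2), Steps II and III in the proof of Theorem \ref{existence} show that every subsequence of $S_k$ has a further subsequence converging to an s-embedding $S$ of $(\Lambda,\theta)$. This limit is cross-free, so $B_z$ is constant. On the fixed face $B_z=\pm I$. Hence $S=S_0$.
\end{proof}

\begin{rem}
Fact (A) is special to isoradial weights. We do not prove rigidity for other critical models, and we do not characterize the models that have a plane-filling s-embedding.
\end{rem}

\section{Appendix}

\subsection{Existence of finite s-embeddings}

We prove Theorem \ref{finite}. Add the outer face $z_\infty$ to obtain a quadrangulation of the sphere with $n$ faces, $2n$ edges and $n+2$ vertices.

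Choose a sign $\epsilon$ for each angle so that the product of the signs is $-1$ at every vertex and in every face. This is possible because the angles are the edges of a connected graph on an even number $2n+2$ of nodes: pair the nodes, and add connecting paths modulo $2$.

A \textbf{spinor} is a real function $X$ on the edges such that, in every inner face,
\[
X_1=X(c_1),\quad X_2=\epsilon_1X(c_2),\quad X_3=\epsilon_1\epsilon_2X(c_3),\quad X_4=\epsilon_1\epsilon_2\epsilon_3X(c_4)
\]
are the values of a local spinor. Here $\epsilon_j$ is the sign of the angle at $v_j$. This imposes two linear conditions for each of the $n-1$ inner faces. So the space of spinors has dimension at least two.

Give each edge the sign $s$ of $X$, chosen arbitrarily where $X=0$. Mark the angle between $c$ and $c'$ if $\epsilon\,s(c)s(c')=-1$. Every vertex and every face then has an odd number of marks. In particular, $z_\infty$ has at most three.

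Call an inner face \emph{dead} if $X$ vanishes on all its sides. Any other inner face has exactly one mark, and at most one side on which $X=0$. If it has such a side, the mark is at an end of that side.

\begin{lem}\label{nodead}
A spinor with a dead face is zero.
\end{lem}

\begin{proof}
Let $D$ be the union of the closed dead faces. Suppose that it consists of $d$ faces and has $r\ge1$ components. Let $k$ be the number of edges with a dead face on exactly one side, and let $k_\infty$ of these lie on $z_\infty$. The boundary of each component contains a cycle. Since $\Lambda$ is simple and bipartite, $k\ge4r$. Also $\chi(D)\le r$.

The complex $D$ has $2d+k/2$ edges, and so it has $\chi(D)+d+k/2$ vertices. Each remaining vertex has at least one mark. We now count the marks available to these vertices.

The $k-k_\infty$ inner faces bordering $D$ along an edge have their marks in $D$. So the inner faces supply at most $n-1-d-(k-k_\infty)$ marks. The outer face supplies at most $3-k_\infty+\tau$, where $\tau=1$ if $k_\infty=4$ and $\tau=0$ otherwise. Therefore
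\[
n+2-\chi(D)-d-k/2\le n+2-d-k+\tau .
\]
This gives $2r\le k/2\le r+\tau$, whence $k=k_\infty=4$. So the boundary of $D$ is that of $z_\infty$, and all inner faces are dead.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By Lemma \ref{nodead}, restriction to any inner face is an isomorphism from spinors to local spinors. Choose a basis $X',X''$, and put $\X=X'+iX''$. On each inner face, $\X_j=A_ze_j$ with $A_z\in GL_2(\R)$. By the choice of basis we can prescribe $A_{z_0}\in GL_2^+(\R)$ on one face $z_0$.

For each angle of an inner face, let $\varphi\in(0,\pi)$ be the unoriented angle between $\X_j$ and $\X_{j+1}$. It is the measure of the set of $\alpha\in[0,\pi)$ for which the spinor $\Re(e^{-i\alpha}\X)$ marks this angle. Such a spinor has at most $(n-1)+3$ marks in all. So each of the $n+2$ vertices has exactly one, and $z_\infty$ has three. Integrating in $\alpha$, we find that the numbers $\varphi$ sum to $\pi$ at every interior vertex. Their sums $\Phi_1,\dots,\Phi_4>0$ at the four boundary vertices add up to $\pi$.

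Around an interior vertex, the ratios $\X_{j+1}/\X_j$ multiply to $-1$. Their arguments are $-\operatorname{sign}(\det A_z)\,\varphi$. Since the $\varphi$ sum to $\pi$, these signs all agree. Every interior edge has an interior end, because $\Lambda$ is simple and bipartite. Hence $\det A_z>0$ for all inner faces.

By Lemma \ref{local}, the relations $S(v^\bullet)-S(v^\circ)=\X^2$ and \eqref{center} define a piecewise affine map of the disk. It sends each face to a positively oriented tangential quadrilateral satisfying \eqref{weight}. The total angle is $2\pi$ at interior vertices and $2\Phi_j<2\pi$ at boundary vertices, so $S$ is locally injective.

The boundary is mapped to a closed four-sided polygon with turning angles $\pi-2\Phi_j\in(-\pi,\pi)$, whose sum is $2\pi$. A four-sided polygon that crosses itself has total turning $0$, so this polygon is simple. By the argument principle, $S$ is a homeomorphism onto the region that it bounds.
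\end{proof}

\end{document}
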